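# The centralizer classification near circle extensions of toral automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the centralizers of all volume-preserving $C^1$-small perturbations of an isometric circle extension of an irreducible hyperbolic toral automorphism $A$, homotopic to $A\times\mathrm{id}$. No ergodicity is assumed. This proves two conjectures of Damjanović, Wilkinson and Xu. The main step is a rigidity theorem for higher rank abelian actions with a single element near such an extension. That theorem needs no invariant volume.

## 1. Introduction

Let $A\in \mathrm{GL}(n,\mathbb Z)$ be hyperbolic, let $M=\mathbb T^n\times\mathbb T$, and let
$$f_0(x,t)=(Ax,\;t+\varphi_0(x)),\qquad \varphi_0\in C^\infty(\mathbb T^n,\mathbb R).$$
Let $r_0\ge1$ be the largest ratio of two Lyapunov exponents of $A$ of the same sign. Fix $r_1\in(r_0,\infty]$, and let $Z(f)$ be the centralizer of $f$ in $\mathrm{Diff}^{r_1}(M)$. The reader may take $r_1=\infty$. We call $Z(f)$ *virtually trivial* if $\langle f\rangle$ has finite index in it. We write $R_\omega$ for the rotation of $\mathbb T$ by $\omega$.

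The matrix $A$ is *irreducible* if its characteristic polynomial is irreducible over $\mathbb Q$. Its centralizer in $\mathrm{GL}(n,\mathbb Z)$ is then a finitely generated abelian group. Its rank $\ell_0$ is the number of real eigenvalues, plus the number of complex pairs, minus one.

### Known results

Damjanović, Wilkinson and Xu [DWX, Theorems 2 and 4] proved the following for irreducible $A\in\mathrm{SL}(n,\mathbb Z)$. If $f\in\mathrm{Diff}^\infty(M)$ is volume-preserving, *ergodic* and $C^1$-close to $f_0$, then $Z(f)$ is virtually one of
$$\mathbb Z^\ell\ \ (1\le \ell\le\max(1,\ell_0-1)),\qquad \mathbb Z\times\mathbb T,\qquad \mathbb Z^{\ell_0}\times\mathbb T\ \ (\ell_0\geq 2).$$
In the second case $f$ is smoothly conjugate to an isometric extension, and in the third to $A\times R_\omega$. In the remarks after those theorems they made two conjectures.

1. In the first case $Z(f)$ is virtually trivial. Their theorem gives this only for $\ell_0\le2$, because their method needs an action of maximal rank.
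2. For every volume-preserving $C^1$-small perturbation of $A\times\mathrm{id}$, ergodic or not, the smooth centralizer is virtually trivial or contains a nontrivial Lie group.

Sandfeldt [Sa] later proved the analogue of the first conjecture on Heisenberg nilmanifolds, without an invariant volume. There the topology forces accessibility, and he points out that the lack of accessible affine models is an obstacle on tori. Lie group structure results for centralizers of accessible maps are in [DWX2, W]. Other rigidity theorems for abelian actions with compact center assume many partially hyperbolic elements [DX], or that the whole action is close to an affine one, with Diophantine conditions [DF, CD]. The Anosov case is the theorem of Rodriguez Hertz and Wang [RHW]. To my knowledge both conjectures have remained open.

### New results

**Theorem A.** *Let $A$ be irreducible. There is a $C^1$-neighborhood $\mathcal U$ of $f_0$ in $\mathrm{Diff}^\infty(M)$ with the following property. If $f\in\mathcal U$ is volume-preserving or accessible, then exactly one of the following holds.*

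1. *$Z(f)$ is virtually trivial.*
2. *$Z(f)$ is virtually $\mathbb Z\times\mathbb T$, and $f$ is $C^\infty$ conjugate to an isometric circle extension of an Anosov diffeomorphism of $\mathbb T^n$.*
3. *$\ell_0\ge2$, $Z(f)$ is virtually $\mathbb Z^{\ell_0}\times\mathbb T$, and $f$ is $C^\infty$ conjugate to $A\times R_\omega$ with $\omega$ irrational.*
4. *$Z(f)$ contains a copy of $\mathrm{Diff}^\infty_c((0,1))$. On some nonempty invariant open set, an iterate of $f$ is $C^\infty$ conjugate to the product of an Anosov diffeomorphism with the identity of $(0,1)$.*

In case 4, $f$ is not topologically transitive, so it is not ergodic. Thus Theorem A proves both conjectures.

For $g\in Z(f)$, the action of $g$ on $H_1(M,\mathbb Z)$ commutes with $A\oplus1$, so it has the form $A_g\oplus(\pm1)$. We say that $f$ *belongs to a higher rank action* if there is a homomorphism $\alpha:\mathbb Z^k\to Z(f)$, with $f$ in its image, such that:

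* the matrices $\rho(a)=A_{\alpha(a)}$ are diagonalizable over $\mathbb C$;
* $\rho$ does not induce a virtually cyclic group on any nontrivial quotient torus of $\mathbb T^n$.

For irreducible $A$, this holds as soon as $\langle A,A_g\rangle\cong\mathbb Z^2$ for one $g\in Z(f)$. No element other than $f$ is assumed to be partially hyperbolic or close to an affine map.

**Theorem B.** *Let $A$ be hyperbolic and diagonalizable over $\mathbb C$, and let $r\ge1$ be an integer. There is a $C^1$-neighborhood $\mathcal U$ of $f_0$ in $\mathrm{Diff}^\infty(M)$ such that the following holds for every $f\in\mathcal U$ that belongs to a higher rank action.*

1. *A $C^r$ diffeomorphism conjugates $f$ to a product $A\times h$. It conjugates every element of $Z(f)$ to the product of an affine map and a circle map.*
2. *If $f$ preserves volume, the conjugacy can be chosen $C^\infty$, with $h$ a rotation.*

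Section 6 shows that $r=\infty$ is impossible in part 1. The results of [DWX] on geodesic flows are not considered here.

### Method

Stable and unstable holonomies over distance $L$ move points along the center by $O(\log L)$. They shrink center arcs by at most a small power of $L$. We play these two estimates against each other, together with a pigeonhole argument for atomic measures, to show that all holonomy around loops is trivial. The triangular structure of normal forms then gives hyperbolicity in every Weyl chamber, and smoothness follows.

We borrow several ideas: the group action defined by $su$-paths [SV, Sa], atomicity from a nonzero center exponent [RW], an elementary form of the invariance principle (see [AV], and [Sa] for higher rank), and returns along Weyl chamber walls [KS].

## 2. Preliminaries

From now on $A$ is diagonalizable over $\mathbb C$, with stable and unstable spaces $E^s,E^u\subset\mathbb R^n$. Let $\kappa$ and $K$ be the smallest and largest absolute values of its Lyapunov exponents. Fix
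$$\theta=\frac{\kappa}{2K},\qquad 0<\varepsilon<\frac{\kappa\theta}2,\qquad \delta=\frac{2\varepsilon}\kappa<\frac12 .$$
We also take $\varepsilon$ small enough for (P3) and (P4) below. The number $\varepsilon$ and the neighborhood $\mathcal U$ depend only on $f_0,r,r_1$. Constants $C$ may depend on $f$ and $\alpha$.

### 2.1. Standard facts

For $\mathcal U$ small, every $f\in\mathcal U$ has the following properties. For (P1)–(P3) see [HPS, PSW] and [DWX, Section 3].

**(P1)** The map $f$ is partially hyperbolic and dynamically coherent. There is a continuous map $\pi:M\to\mathbb T^n$, homotopic to the projection, with $\pi f=A\pi$. Its fibers $M_x$ are the center leaves, and the coordinate $t$ maps each of them diffeomorphically onto $\mathbb T$. The map $\pi$ sends stable and unstable leaves homeomorphically onto those of $A$.

We measure distances in fibers with $t$, and write $g'$ for the derivative along fibers in this coordinate. We may assume $e^{-\varepsilon}\le f'\le e^{\varepsilon}$.

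**(P2)** Write $E^s=E_1\oplus\dots\oplus E_l$ according to the moduli of the eigenvalues, weakest contraction first. There is a corresponding dominated splitting $E^s_f=E^f_1\oplus\dots\oplus E_l^f$, close to that of $f_0$. Its rates are within a factor $e^{\pm\varepsilon}$ of those of $A$. The same holds for $E^u$.

**(P3)** For a finite $R$ fixed in advance, the center, center-stable and center-unstable leaves are uniformly $C^R$. The stable and unstable foliations are uniformly $C^R$ inside center-stable and center-unstable leaves. We take $R=r+n+2$, with $r=1$ for Theorem A.

**(P4) Normal forms** [K, Theorem 4.6 and Remark 4.7]. Let $\mathcal W$ be an $f$-invariant foliation with uniformly $C^\infty$ leaves, whose tangent bundle is a direct sum of subbundles of the $E^f_i$. There are $C^\infty$ diffeomorphisms $\mathcal N_p:\mathcal W(p)\to T_p\mathcal W$, continuous in $p$ in the local $C^\infty$ topology, with $\mathcal N_p(p)=0$ and $D_p\mathcal N_p=\mathrm{id}$, such that:

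* if $g\in Z(f)$ preserves $\mathcal W$, then $\mathcal N_{gp}\,g\,\mathcal N_p^{-1}$ is a sub-resonance map;
* if $q\in\mathcal W(p)$, then $\mathcal N_q\mathcal N_p^{-1}$ is a sub-resonance map composed with a translation;
* $\mathcal N_p$ sends the strong subfoliations of $\mathcal W(p)$ to the corresponding linear foliations.

The same holds on the unstable side.

Here a *sub-resonance map* is a polynomial map fixing $0$, with invertible derivative at $0$, subject to the following rule. If $-\kappa_j$ is the exponent of $A$ on $E_j$, the $i$-th component has only terms whose degrees $s_j$ in the block variables $y_j$ satisfy $\sum s_j\kappa_j\le\kappa_i$. These maps have bounded degree and are closed under composition and inversion. Together with translations they generate a finite-dimensional Lie group. They have the triangular form
$$y\mapsto\big(L_iy_i+Q_i(y_1,\dots,y_{i-1})\big)_i,\qquad L_i\text{ linear},\quad Q_i(0)=0. \tag{1}$$

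We also use **Journé's lemma** [J]. A function that is uniformly $C^\infty$ along two transverse continuous foliations with uniformly $C^\infty$ leaves is $C^\infty$, with uniform bounds. This statement is local.

Finally, the mean value theorem gives the following fact.

**(D)** Let $g$ be a $C^1$ diffeomorphism that permutes the fibers and preserves their orientation. Let $Y$ be a nonempty closed subset of a fiber, and let $p\notin Y$ lie in that fiber. Then
$$\Big|\log\frac{\operatorname{dist}(gp,gY)}{\operatorname{dist}(p,Y)}-\log g'(p)\Big|$$
is bounded by a constant depending on $g$. It tends to $0$ uniformly as $\operatorname{dist}(p,Y)\to0$.

### 2.2. Holonomies

For $v\in E^s$, let $\eta(v)p$ be the point of the stable leaf of $p$ lying over $\pi(p)+v$. Define $\eta(v)$ for $v\in E^u$ in the same way. This gives continuous actions of $E^s$ and $E^u$ on $M$, and $\eta(v)'(p)$ is continuous in $(v,p)$.

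We lift both actions to $\hat M=\mathbb T^n\times\mathbb R$. The fibers of $\hat M$ are ordered lines. For two points in one fiber we write $p-q$ for $t(p)-t(q)$.

A curve whose $f$-iterates have bounded length lies in a fiber, because $A$ is hyperbolic. Hence every $g\in Z(f)$ permutes the fibers and covers a homeomorphism commuting with $A$. By [AP] this homeomorphism is affine, $x\mapsto A_gx+b_g$, and $b_g$ lies in the finite set $\mathrm{Fix}(A)$. Since $g$ also preserves the stable and unstable foliations,
$$g\,\eta(v)\,g^{-1}=\eta(A_gv). \tag{2}$$
The map $g$ lifts to $\hat M$, and (2) holds for each lift.

**Lemma 1.** *There are $C,\theta'>0$ such that for all $v\in E^s\cup E^u$ and $p\in\hat M$:*

* *(a) if $|v|\le1$, then $d(\eta(v)p,p)\le C|v|^\theta$ and $|\log\eta(v)'(p)|\le C|v|^{\theta'}$;*
* *(b) $|t(\eta(v)p)-t(p)|\le C\log(2+|v|)$;*
* *(c) $\eta(v)'(p)\ge C^{-1}(1+|v|)^{-\delta}$.*

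*Proof.* Take $0\neq v\in E^s$; the unstable case is symmetric.

For (a), let $m=\lfloor K^{-1}\log(1/|v|)\rfloor$. Then $A^{-m}v$ is bounded and $\eta(v)=f^m\eta(A^{-m}v)f^{-m}$. So the stable distance from $p$ to $\eta(v)p$ is at most $Ce^{-(\kappa-\varepsilon)m}\le C|v|^\theta$. By (2) and the chain rule,
$$\log\eta(v)'(p)=\sum_{j\ge0}\big(\log f'(f^jp)-\log f'(f^j\eta(v)p)\big).$$
The center bundle is Hölder, so $\log f'$ is Hölder. The second bound follows.

For (b) and (c), write $\eta(v)=f^{-m}\eta(A^mv)f^m$ with $m=\lceil\kappa^{-1}\log(1+|v|)\rceil$. The vector $A^mv$ is bounded. Each of the $2m$ factors $f^{\pm1}$ changes $t$ by a bounded amount and has fiber derivative at least $e^{-\varepsilon}$. ∎

Let $G$ be the group of homeomorphisms of $\hat M$ generated by the $\eta(v)$. It also acts on $M$. Let $H$ be the normal subgroup of all products $\eta(v_1)\cdots\eta(v_j)$ with $\sum v_i=0$ in $\mathbb R^n$. It preserves each fiber, and $Z(f)$ normalizes it. Replacing each $v_i$ by $sv_i$, $0\le s\le1$, joins any $c\in H$ to the identity by a path $c_s$ in $H$.

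Let $\hat\Lambda$ be the set of points fixed by all of $H$, and let $\Lambda$ be its projection to $M$. Both are closed and $G$-invariant. A nontrivial $H$-orbit is a connected homogeneous subset of a line, so it is an open interval. The nontrivial orbits are therefore exactly the components of the sets $\hat M_x\setminus\hat\Lambda$.

A *graph* will mean the image of a continuous section of $\pi$.

**Lemma 2.** *The $G$-orbit of each point of $\hat\Lambda$ is a graph.*

*Proof.* On $\hat\Lambda$ the actions of $E^s$ and $E^u$ commute, so they define an action of $\mathbb R^n$. We show that $\mathbb Z^n$ acts trivially.

Let $\gamma=\gamma^s+\gamma^u\in\mathbb Z^n$ and $T=\eta(\gamma^s)\eta(\gamma^u)$. Then $T$ preserves each fiber, and $T^j=\eta(j\gamma^s)\eta(j\gamma^u)$ on $\hat\Lambda$. Suppose $Tp\ne p$ for some $p\in\hat\Lambda$. The sequence $T^jp$ is monotone, and Lemma 1(c) gives
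$$|T^{j+1}p-T^jp|\ge C^{-1}(1+j)^{-2\delta}\,|Tp-p|.$$
Summing, $|T^Lp-p|\ge C^{-1}L^{1-2\delta}$. This contradicts Lemma 1(b). ∎

A *slab* is the closed region of $\hat M$ between two distinct $G$-invariant graphs. By Lemma 2, each component of $\hat M\setminus\hat\Lambda$ is either $\hat M$ or the interior of a slab. It is a single $G$-orbit.

**Lemma 3.** *Let $H_*\le H$ be a subgroup in which each element is joined to the identity by a path $c_s$ as above. Let $J$ be a nontrivial $H_*$-orbit. Suppose $c'(p)=1$ whenever $c\in H_*$ fixes $p\in J$. Then $H_*$ preserves a measure on $J$ with continuous positive density. In particular, an element with a fixed point in $J$ is the identity on $J$.*

*Proof.* Fix $p_0\in J$ and put $w(cp_0)=c'(p_0)$. This is well defined by hypothesis. The map $s\mapsto c_sp_0$ is a quotient map from $[0,1]$ onto an interval containing $p_0$ and $cp_0$. Its composition with $w$ is continuous. Hence $w$ is continuous on $J$. The chain rule gives $w(cp)=c'(p)w(p)$, so $dt/w$ is invariant. ∎

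**Lemma 4.** *Let $X$ be $M$, or a slab invariant under a lift of $f^\nu$, where $\nu\geq1$. Suppose the derivatives $(f^{\nu m})'$, $m\in\mathbb Z$, are uniformly bounded on $X$. Then (P3) holds with $R=\infty$, locally uniformly in the interior of $X$.*

*Proof.* This is the usual bootstrap. Suppose the fibers of $X$ are uniformly $C^j$. Apply the $C^j$ section theorem [HPS, §3] over their disjoint union, to the graph transforms of $Df^{\pm\nu m}$ with $m$ large. These contract exponentially in $m$, while the base maps have bi-Lipschitz constants independent of $m$.

It follows that $E^s_f,E^u_f,E^{cs}_f,E^{cu}_f$ are uniformly $C^j$ along fibers. So is $E^c_f$, and therefore the fibers are uniformly $C^{j+1}$. By induction this holds for all $j$.

Now write a center-stable leaf locally as the graph of a function. It is foliated by center and stable leaves, so Journé's lemma shows that it is $C^\infty$. A second application shows that $E^s_f$ is $C^\infty$ on it. The unstable side is symmetric. ∎

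## 3. Higher rank forces trivial holonomy

In Sections 3 and 4, $f$ belongs to a higher rank action $\alpha$. Decompose $\mathbb R^n=\bigoplus V_i$ into the Lyapunov spaces of $\rho$. In a suitable Euclidean norm, $\rho(a)$ is conformal on $V_i$ with factor $e^{\chi_i(a)}$, where $\chi_i$ is a nonzero linear functional. Each $V_i$ lies in $E^s$ or $E^u$. An element $a\in\mathbb Z^k$ is *regular* if no $\chi_i(a)$ vanishes.

For each $i$, put
$$W_i=\bigoplus_{\chi_j\notin\mathbb R\chi_i}V_j,$$
and let $G_i^\perp$ be the group generated by the corresponding $\eta(V_j)$. Then
$$W_i\text{ has dense image in }\mathbb T^n. \tag{3}$$
Indeed, otherwise its closure is a proper invariant subtorus. On the quotient, all Lyapunov functionals are multiples of $\chi_i$. The induced integer matrices are simultaneously diagonalizable, so those with $|\chi_i|\le C$ form a bounded, hence finite, set. The induced group is then virtually cyclic, which is excluded.

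We pass to a finite index subgroup containing $f$, so that each $\alpha(a)$ covers the linear map $\rho(a)$ and preserves the orientation of the fibers. Property (3) is unaffected.

**Proposition 5.** *The group $H$ is trivial.*

It suffices to show that all the groups $\eta(V_i)$ commute with each other. Lemma 7 does this for nonproportional functionals, and Lemma 8 for proportional ones.

**Lemma 6.** *Let $\mu$ be an ergodic $\alpha$-invariant probability measure on $M$ that projects to Lebesgue measure. If the functional $\chi_c(a)=\int\log\alpha(a)'\,d\mu$ is nonzero, then $\mu(\Lambda)=1$.*

*Proof.* For each $a$, the Birkhoff limit of $\frac1m\log\alpha(ma)'(p)$ is an $\alpha$-invariant function. So it equals $\chi_c(a)$ almost everywhere. Let $\mu_x$ be the conditional measures on the fibers.

*Step 1: the $\mu_x$ are atomic.* Choose $a$ with $\chi_c(a)<0$. By uniform continuity of $\log\alpha(a)'$, almost every $p$ has a neighborhood $I$ in its fiber such that the length of $\alpha(ma)I$ tends to $0$. These arcs all have the same positive conditional mass.

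If almost every $\mu_x$ were nonatomic, Egorov's theorem would give a positive measure set of $x$ on which short arcs have uniformly small mass. Poincaré recurrence to this set gives a contradiction. So atoms exist.

The function $p\mapsto\mu_{\pi p}(\{p\})$ is $\alpha$-invariant, hence constant. Thus $\mu_x$ is uniform on a set $S(x)$ of $N$ points, with $N$ independent of $x$.

For $v\in V_i$ put $S_v(x)=\eta(v)S(x-v)$. These are the atoms of $\eta(v)_*\mu$. By Lusin's theorem, $v\mapsto S_v$ is continuous for convergence in measure.

*Step 2: if $\chi_c$ is not a positive multiple of $\chi_i$, then $\eta(V_i)$ preserves $\mu$.* Choose $a$ with $\chi_i(a)<0<\chi_c(a)$. Fix $v\in V_i$ and put $p_m=\alpha(ma)p$. By (2),
$$D_m(p):=\operatorname{dist}\big(p_m,\alpha(ma)S_v(\pi p)\big)=\operatorname{dist}\big(p_m,S_{\rho(ma)v}(\pi p_m)\big).$$
Since $\rho(ma)v\to0$ and $\mu$ is invariant, $D_m\to0$ in measure.

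Let $B=\{D_0>0\}$. By (D), the functions
$$\log D_{m+1}(p)-\log D_m(p)-\log\alpha(a)'(p_m)$$
are uniformly bounded on $B$ and tend to $0$ in measure. Averaging in $m$ shows that $\frac1m\log D_m\to\chi_c(a)>0$ in measure on $B$. But $D_m\le1$, so $\mu(B)=0$. Hence $S\subset S_v$ almost everywhere, and equality holds by cardinality.

*Step 3: the same holds if $\chi_c=\lambda\chi_i$ with $\lambda>0$.* Evaluating at $f$ gives $\lambda\le\varepsilon/\kappa<\theta$. By Step 2, $G_i^\perp$ preserves $\mu$.

Let $v\in V_i$ and $w\in V_j\subset W_i$. We first claim that
$$\eta(v)\eta(w)p=\eta(w)\eta(v)p\quad\text{for $\mu$-almost every }p. \tag{4}$$
Put $c=\eta(-v)\eta(-w)\eta(v)\eta(w)$, and choose $a$ with $\chi_j(a)<\chi_i(a)<0$. By (2) and Lemma 1(a),
$$\operatorname{dist}(\alpha(ma)p,\alpha(ma)cp)\le Ce^{m\theta\chi_i(a)}.$$
If $p$ is typical and $cp\ne p$, then (D) shows that this distance has exponential rate $\chi_c(a)=\lambda\chi_i(a)>\theta\chi_i(a)$. This contradiction proves (4).

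By (3), a $G_i^\perp$-invariant set of positive $\mu$-measure contains the same number of atoms in almost every fiber. So $\mu$ has at most $N$ ergodic components for $G_i^\perp$. The map $f$ permutes them, so some $f^\nu$ fixes each of them.

It suffices to show that each component $\mu^0$ is $\eta(V_i)$-invariant. For the rest of this step, $S$ and $S_v$ denote the atoms of $\mu^0$ and $\eta(v)_*\mu^0$. By (4), every $S_v$ is $G_i^\perp$-equivariant. By ergodicity, $S_v(x)$ and $S(x)$ are either almost always equal or almost always disjoint.

The stabilizer of $\mu^0$ in $V_i$ is a closed subgroup invariant under $A^{\pm\nu}$. One of these two maps is a contraction of $V_i$, so the stabilizer is a linear subspace. Let $V'$ be its orthogonal complement in $V_i$, which is also $A^\nu$-invariant. Suppose $V'\ne0$. The function
$$\Delta(v)=\int\operatorname{dist}(S(x),S_v(x))\,dx$$
is continuous and positive on $V'\setminus\{0\}$. Here dist is the least distance between the two sets. The bounds on $f'$ give $\Delta(A^{\pm\nu}v)\ge e^{-\nu\varepsilon}\Delta(v)$. Iterating from a compact annulus, we get
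$$\Delta(v)\ge C^{-1}|v|^{\varepsilon/\kappa}\qquad(v\in V',\ 0<|v|\le1). \tag{5}$$

Fix a unit vector $v\in V'$ and a large integer $L$. For almost every $x$, the sets $S_{jv/L}(x)$, $0\le j\le L$, are pairwise disjoint subsets of the circle $M_x$. Join $j\ne j'$ by an edge if a point of the $j$-th set and a point of the $j'$-th set are consecutive in the union.

This combinatorial graph is connected, so it has at least $L$ edges. By equivariance and (3), it is the same for almost every $x$. Different edges are realized by disjoint open arcs, and the circle has length $1$. So for some edge $\{j,j'\}$,
$$\int\operatorname{dist}\big(S_{jv/L}(x),S_{j'v/L}(x)\big)\,dx\le 1/L.$$
Apply $\eta(-jv/L)$, which is uniformly Lipschitz on fibers. This gives $\Delta((j'-j)v/L)\le C/L$. By (5) the left side is at least $C^{-1}L^{-\varepsilon/\kappa}$. This is impossible for large $L$, so $V'=0$.

*Step 4: conclusion.* Now $G$ preserves $\mu$. Let $c\in H$, with its path $c_s$. For each $s$, the map $c_s$ permutes the $N$ atoms in almost every fiber. Its translation number on $\hat M_x$ is continuous in $(s,x)$, so it lies in $\frac1N\mathbb Z$ for all $(s,x)$. It vanishes at $s=0$, hence everywhere. Therefore $c$ fixes the lifts of the atoms. By continuity it fixes the lift of $\operatorname{supp}\mu$. ∎

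**Lemma 7.** *If $\chi_i$ and $\chi_j$ are not proportional, then $\eta(V_i)$ and $\eta(V_j)$ commute.*

*Proof.* Let $u(p)$ be the distance from $p$ to $\Lambda$ within its fiber, with $u\equiv1$ if $\Lambda=\emptyset$. By Lemma 2, $\Lambda$ is a closed union of graphs, so $u$ is continuous. Define
$$\psi(b,p)=\log\alpha(b)'(p)+\log u(p)-\log u(\alpha(b)p)\qquad(p\notin\Lambda),$$
and set $\psi(b,p)=0$ on $\Lambda$. By (D), $\psi$ is a continuous cocycle over $\alpha$.

Let $c$ be the commutator of $\eta(v)$ and $\eta(w)$, where $v\in V_i$ and $w\in V_j$. Choose a regular $a$ with $\chi_i(a),\chi_j(a)<0$, and put $c_m=\alpha(ma)\,c\,\alpha(-ma)$. By (2) and Lemma 1(a), there is $\beta>0$ such that both the displacement of $c_m$ and $|c_m'-1|$ are at most $Ce^{-\beta m}$. Since $c_m$ fixes $\hat\Lambda$,
$$\operatorname{dist}(c_mq,q)\le Ce^{-\beta m}u(q)\qquad\text{for all }q. \tag{6}$$

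Suppose $c\ne\mathrm{id}$. It is not a deck transformation, because $c_m\to\mathrm{id}$. So it moves a nonempty open set of points of $M$. Choose such a point $p$ whose projection equidistributes under $\rho(a)$, and put $p_m=\alpha(ma)p$. By (D),
$$\log\operatorname{dist}(c_mp_m,p_m)=\log\alpha(ma)'(p)+o(m).$$
Together with (6), this gives $\limsup\frac1m\psi(ma,p)\le-\beta$.

Consider the $\alpha(a)$-invariant probability measures that project to Lebesgue measure and satisfy $\int\psi(a,\cdot)\le-\beta$. This set is compact and convex. It contains every limit of the empirical measures of $p$. It is $\alpha$-invariant, because
$$\psi(a,\alpha(b)q)=\psi(a,q)+\psi(b,\alpha(a)q)-\psi(b,q).$$
By the Markov–Kakutani theorem it contains an $\alpha$-invariant measure. Some ergodic component $\mu$ of that measure projects to Lebesgue measure and has $\int\psi(a,\cdot)\,d\mu<0$.

Since $\psi$ vanishes on $\Lambda$, ergodicity gives $\mu(\Lambda)=0$. Off $\Lambda$, the function $\psi(a,\cdot)-\log\alpha(a)'$ is bounded and is a measurable coboundary, so its integral is zero. Hence $\chi_c(a)<0$. This contradicts Lemma 6. ∎

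Now fix $i$. Let $G_i$ be generated by the $\eta(V_j)$ with $\chi_j\in\mathbb R\chi_i$. Let $H_i\le G_i$ consist of the words in these generators with total displacement zero. It is the commutator subgroup of $G_i$. By Lemma 7, $G_i$ commutes with $G_i^\perp$, so $H_i$ is normal in $G$.

**Lemma 8.** *The group $H_i$ is trivial.*

*Proof.* *Step 1: if $c\in H_i$ fixes $p\in\hat M$, then $c'(p)=1$.* Suppose instead that $c'(p)=\lambda\ne1$, and let
$$\Sigma=\{q\in\hat M: cq=q,\ c'(q)=\lambda\}.$$
This set is closed, and it is invariant under $G_i^\perp$ and under deck transformations. Between two fixed points in a fiber there is a point where $c'=1$. So the points of $\Sigma$ in each fiber are uniformly separated.

The number of points of $\Sigma/\mathbb Z$ in $M_x$ is therefore finite and upper semicontinuous in $x$. By (3) it is a constant $N$. It follows that $\Sigma/\mathbb Z\to\mathbb T^n$ is a covering.

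Pull this covering back to $\mathbb R^n$. Its sheets are given by ordered continuous functions $\sigma_m:\mathbb R^n\to\mathbb R$, $m\in\mathbb Z$, with
$$\sigma_{m+N}=\sigma_m+1,\qquad \sigma_m(x+\gamma)=\sigma_{m+\xi(\gamma)}(x)\quad(\gamma\in\mathbb Z^n),$$
for a homomorphism $\xi:\mathbb Z^n\to\mathbb Z$. Extend $\xi$ linearly. Then $\sigma_0-\xi/N$ is bounded.

For $w\in V_j\subset W_i$, an orbit of the flow $\eta(sw)$ in $\Sigma$ follows one sheet. Lemma 1(b) therefore gives $\xi(w)=0$. By (3), an integral functional that vanishes on $W_i$ is zero. Hence $\sigma=\sigma_0$ defines a $G_i^\perp$-invariant graph in $\hat M$.

Let $\eta(v)$ be a generator of $G_i$. It maps this graph to the graph of a function $\sigma_v$, which is also $G_i^\perp$-invariant. By (3) the two graphs are equal or disjoint. If they are disjoint, the sequence $\sigma_{jv}$ is monotone, and Lemma 1(c) gives
$$|\sigma_{(j+1)v}-\sigma_{jv}|\ge C^{-1}(1+j)^{-\delta}\min|\sigma_v-\sigma|.$$
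Summing over $j$ contradicts Lemma 1(b).

So $G_i$ preserves the graph, and also the lift $\mu$ of Lebesgue measure to it. The map $g\mapsto\int\log g'\,d\mu$ is a homomorphism $G_i\to\mathbb R$, so it vanishes on $H_i$. But its value at $c$ is $\log\lambda\ne0$. This proves Step 1.

*Step 2: an order on $H_i$.* Suppose $H_i$ moves a point, and let $U$ be the component of $\hat M\setminus\hat\Lambda$ containing that point. The common fixed set of $H_i$ is $G$-invariant, and $U$ is one $G$-orbit. So $H_i$ has no common fixed point in $U$. Its orbits there are open in fibers, so it is transitive on each interval $U_x=U\cap\hat M_x$.

By Step 1 and Lemma 3, an element $c\in H_i$ with a fixed point in $U_x$ is the identity on $U_x$. The set of such $x$ is closed and $W_i$-invariant, so it is empty or all of $\mathbb T^n$. As $U$ is connected, each $c\in H_i$ satisfies $c>\mathrm{id}$, $c=\mathrm{id}$ or $c<\mathrm{id}$ throughout $U$. Thus $H_i|_U$ is totally ordered by pointwise comparison. Conjugation by $G_i$ preserves this order.

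*Step 3: large commutators.* There are generators $\eta(v),\eta(w)$ of $G_i$ that do not commute on $U$. For $j\in\mathbb Z$ put
$$T_j=\eta(w)\eta(jv)\eta(-w)\eta(-jv),\qquad c_j=\eta(jv)\,T_1\,\eta(-jv).$$
Then $T_{j+1}=T_jc_j$. By Step 2, all the $c_j$ move points of $U$ in the same direction, and the sequence $(c_j)$ is monotone.

Fix $p\in U$. The sequence $T_jp$ is monotone. Moreover $|c_jp-p|\ge|c_0p-p|>0$, either for all $j\ge0$ or for all $j\le0$. For those $j$, Lemma 1(c) gives
$$|T_{j+1}p-T_jp|=|T_j(c_jp)-T_j(p)|\ge C^{-1}(1+|j|)^{-2\delta}.$$
So $|T_Lp-p|\ge C^{-1}|L|^{1-2\delta}$ as $L\to+\infty$ or as $L\to-\infty$. Lemma 1(b) bounds the same quantity by $C\log(2+|L|)$, a contradiction. ∎

This proves Proposition 5. By Lemma 2, $\eta$ now defines a continuous action of $\mathbb T^n$ on $M$. Let $\iota:\mathbb T\to M_0$ be the parametrization of the fiber over $0$ by $t$. Then
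$$\Xi(x,y)=\eta(x)\,\iota(y)$$
is a homeomorphism of $M$. By (2), for every $g\in Z(f)$ there is a circle homeomorphism $h_g$ with
$$\Xi^{-1}g\,\Xi(x,y)=(A_gx+b_g,\;h_g(y)). \tag{7}$$

## 4. Smoothness: proof of Theorem B

### 4.1. Hyperbolicity in every chamber

**Lemma 9.** *For every regular $a$, the cocycle $D\alpha(a)$ is uniformly hyperbolic on each $E_i^f$, and likewise on each unstable block.*

*Proof.* The bundles $E_i^f$ are characterized by growth rates under $f$, so $D\alpha$ preserves them. We shall conjugate $D\alpha|E_i^f$ topologically to $\rho|E_i$.

Let $\mathcal F_i$ be the strong stable foliation tangent to $E_i^f\oplus\dots\oplus E_l^f$. Let $P_i$ be the projection of $\mathbb R^{n+1}$ onto $E_{\ge i}=E_i\oplus\dots\oplus E_l$ along the other eigenspaces and the vertical direction.

On $T\mathcal F_i$ this projection is uniformly invertible. This is true for $f_0$, hence for $f\in\mathcal U$ when $\mathcal U$ is small. Lifted leaves are complete, so $P_i$ maps each of them onto $E_{\ge i}$ by a uniformly bi-Lipschitz diffeomorphism. The lift of $\pi$ is at bounded distance from the coordinate projection. Therefore
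$$d_{\mathcal F_i}(q,\eta(v)q)\le C|P_iv|+C\qquad\text{whenever }v\in E^s,\ \eta(v)q\in\mathcal F_i(q). \tag{8}$$
If also $P_iv=0$, we can apply (8) to all backward iterates. Since $f^{-1}$ expands $\mathcal F_i$, this gives $v=0$.

Hence the continuous map
$$\Theta^i_p:\mathcal F_i(p)\to E_{\ge i},\qquad \eta(v)p\mapsto P_iv,$$
is injective. By (8) it is uniformly proper. By invariance of domain it is a homeomorphism, and its inverse depends continuously on $p$.

Use the normal forms of the stable foliation. For $v\in E_i$, let $\Psi_p(v)\in E_i^f(p)$ be the $i$-th component of $\mathcal N_p((\Theta_p^i)^{-1}v)$. This is continuous in $(p,v)$, and $\Psi_p(0)=0$. On $\mathcal F_i(p)$ the first $i-1$ normal coordinates vanish. So (1) and (2) give
$$D_p\alpha(b)\circ\Psi_p=\Psi_{\alpha(b)p}\circ\rho(b)\qquad(b\in\mathbb Z^k). \tag{9}$$

The map $\Psi_p$ is injective. Indeed, suppose $\Psi_p(v)=\Psi_p(v')$. The two corresponding points of $\mathcal F_i(p)$ then lie in one leaf of $\mathcal F_{i+1}$, where the leaves of $\mathcal F_{l+1}$ are points. They differ by some $\eta(z)$ with $P_iz=v-v'\in E_i$, so $P_{i+1}z=0$. By injectivity of $\Theta^{i+1}$ they coincide.

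By invariance of domain and compactness of $M$, the image of the unit ball under $\Psi_p$ contains a ball about $0$ of uniform radius. Applying (9) to the iterates $f^{-m}$ shows that $\Psi_p$ is onto and uniformly proper. Thus $\Psi:M\times E_i\to E_i^f$ is a homeomorphism.

Let $E_i=E_i^-\oplus E_i^+$ be the hyperbolic splitting of $\rho(a)$. By (9), $\Psi_p(E_i^-)$ is exactly the set of vectors in $E_i^f(p)$ that tend to $0$ under $D\alpha(ma)$ as $m\to+\infty$. It is therefore a *linear* subspace. It is homeomorphic to $E_i^-$, so it has the same dimension.

The union of these subspaces is closed, so they form a continuous subbundle. The convergence to $0$ is uniform on its unit vectors, hence exponential. The same argument applies to $\Psi_p(E_i^+)$ in backward time. The two subbundles meet only in zero and have complementary dimensions. ∎

A *coarse space* $V$ is the sum of all $V_j$ whose functionals are positive multiples of a given Lyapunov functional $\chi$. We claim that the $\eta(V)$-orbits form an $\alpha$-invariant foliation $\mathcal W^V$ to which (P4) applies.

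Suppose $V\subset E^s$. Then $V$ is the intersection of $E^s$ with the stable spaces of finitely many regular elements $\rho(a_1),\dots,\rho(a_j)$. By (P4), the $\alpha(a)$ are uniformly $C^\infty$ along stable leaves. By Lemma 9 they are hyperbolic there for regular $a$. Since they commute, the projections of their hyperbolic splittings commute.

Apply the stable manifold theorem to $\alpha(a_1)$ inside stable leaves, then to $\alpha(a_2)$ inside the resulting leaves, and so on. By (2), the final leaves are the $\eta(V)$-orbits. They are uniformly $C^\infty$. Their tangent bundle is the intersection of the stable bundles, so it is a sum of subbundles of the $E_i^f$. This proves the claim. The case $V\subset E^u$ is symmetric.

A regular element $a$ contracts or expands $T\mathcal W^V$ according to the sign of $\chi(a)$. Different coarse spaces have different sign patterns, so
$$E^s_f\oplus E^u_f=\bigoplus_V T\mathcal W^V. \tag{10}$$

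### 4.2. Smoothness of the torus orbits

Let $V$ be a coarse space, or $E^s$, or $E^u$. Using the normal forms of its orbit foliation, put
$$\Phi_p(v)=\mathcal N_p(\eta(v)p)\qquad(v\in V).$$
These homeomorphisms and their inverses depend continuously on $p$. For $g\in Z(f)$ with $A_gV=V$, the map
$$\Phi_{gp}\,A_g\,\Phi_p^{-1}=\mathcal N_{gp}\,g\,\mathcal N_p^{-1} \tag{11}$$
is a sub-resonance map.

We need a closedness property. Suppose $p_m\to p$, $q_m\to q$ and $B_m\to B$ in $\mathrm{GL}(V)$. If all $\Phi_{q_m}B_m\Phi_{p_m}^{-1}$ are sub-resonance maps, then so is $\Phi_qB\Phi_p^{-1}$, and the coefficients converge. Indeed, these maps and their inverses are polynomials of bounded degree that converge locally uniformly.

Write $p\sim_Vq$ if $\Phi_q\Phi_p^{-1}$ is a sub-resonance map. This is a closed equivalence relation. When $p\sim_Vq$, the map $\eta(v)p\mapsto\eta(v)q$ is a $C^\infty$ diffeomorphism between leaves. It depends continuously on the related pair $(p,q)$ in the local $C^\infty$ topology. For $V=E^s$ or $E^u$, none of this uses higher rank.

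**Lemma 10.** *For each coarse space $V$, the map $V\to\mathcal W^V(p)$, $v\mapsto\eta(v)p$, is a $C^\infty$ diffeomorphism. Its derivatives of every order are bounded uniformly in $p$.*

*Proof.* Let $\chi=\chi_i$ define $V$, and let $z\in V_j\subset W_i$. Choose a ray in $\ker\chi$ on which $\chi_j$ is negative. Choose $b_m\in\mathbb Z^k$ tending to infinity at bounded distance from this ray. Then $\rho(b_m)z\to0$, while $\rho(b_m)|V$ stays in a compact subset of $\mathrm{GL}(V)$.

Let $q=\eta(z)p$. Along a subsequence, $\rho(b_m)|V\to B$, and $\alpha(b_m)p$ and $\alpha(b_m)q$ converge to the same point $p_*$. By (11) and closedness, both $\Phi_{p_*}B\Phi_p^{-1}$ and $\Phi_{p_*}B\Phi_q^{-1}$ are sub-resonance maps. Hence $p\sim_Vq$.

By transitivity, closedness and (3), we get $p\sim_V\eta(x)p$ for every $x\in\mathbb T^n$. In particular, for $v\in V$ and $q=\eta(v)p$, the map
$$\mathcal N_p\,\eta(v)\,\mathcal N_p^{-1}=(\mathcal N_p\mathcal N_q^{-1})(\Phi_q\Phi_p^{-1})$$
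belongs to the Lie group generated by translations and sub-resonance maps.

This defines a continuous, hence smooth, homomorphism from $V$ to that Lie group. It depends continuously on $p$, and so does its differential, as one sees by taking logarithms near the identity. Therefore $v\mapsto\eta(v)p$ is smooth, and its derivatives at $0$ are continuous in $p$. The group law gives the same bounds at every $v$. The action on the leaf is free and transitive, so the orbit map is a diffeomorphism. ∎

*Proof of Theorem B.* By Lemma 10, $\Xi$ has bounded derivatives of all orders along each coarse space. By (P3), it has bounded derivatives up to order $R$ in $y$. These constant directions span $\mathbb R^{n+1}$. So the Fourier coefficients of the periodic part of $\Xi$ are $O(|m|^{-R})$, $m\in\mathbb Z^{n+1}$. Hence $\Xi$ is $C^{R-n-2}=C^r$.

Its derivative is invertible by Lemma 10 and (10). Together with (7), this proves part 1, with $h=h_f$.

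Suppose $f$ preserves volume. Pull the volume back by $\Xi$ and project it to $\mathbb T$. The result is an $h$-invariant measure with continuous positive density. So the derivatives $(h^m)'$, and hence $(f^m)'$, are uniformly bounded for $m\in\mathbb Z$.

By Lemma 4 we may now take $R=\infty$, so $\Xi$ is $C^\infty$. The invariant density of $h$ is then $C^\infty$. Its distribution function conjugates $h$ smoothly to a rotation. ∎

## 5. Proof of Theorem A

The four kinds of centralizer are mutually exclusive. We show that one of the alternatives holds.

### 5.1. Reduction to symmetries that fix every fiber

Suppose the group $\{A_g:g\in Z(f)\}$ has rank at least two. Then $f$ belongs to a higher rank action. By Proposition 5 and Lemma 2 it is not accessible, so it preserves volume. By Theorem B it is smoothly conjugate to $A\times R_\omega$.

If $\omega$ is rational, alternative 4 holds. If $\omega$ is irrational, every circle homeomorphism commuting with $R_\omega$ is a rotation. By (7), $Z(f)$ is then the product of $\mathbb T$ with the affine centralizer of $A$. This is alternative 3.

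We may therefore assume the rank is one. Let $Z^c$ be the group of $g\in Z(f)$ that preserve every fiber and its orientation. There are only finitely many possible $b_g$, so $\langle f\rangle\times Z^c$ has finite index in $Z(f)$. If $Z^c$ is finite, alternative 1 holds. Assume from now on that it is infinite. By (2), it commutes with $G$.

For $p,q$ in one fiber, write $p\approx q$ if $p\sim_{E^s}q$ and $p\sim_{E^u}q$. This is a closed, $f$-invariant equivalence relation. By (11), $p\approx gp$ for all $g\in Z^c$. There are two cases.

*Case (a): $Z^c$ acts freely on $M$.* It has no finite orbit on any fiber. So it has a unique minimal set on each fiber, and that set lies in every orbit closure [Gh, Proposition 5.6]. Hence all points of a fiber are equivalent. Put $X=M$ and $\nu=1$.

*Case (b): some $g\in Z^c\setminus\{\mathrm{id}\}$ has a fixed point.* Lift $g$ to $\hat M$ so that it has a fixed point. Its fixed set is closed and $G$-invariant, so it meets every fiber.

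Take a component of the complement of this set in one fiber. Its endpoints lie in $\hat\Lambda$, since otherwise their $H$-orbits would be open intervals of fixed points. By Lemma 2 they determine a slab $X$. The interior of $X$ projects injectively onto a component of $M\setminus\mathrm{Fix}(g)$.

In particular $f$ is not accessible, so it preserves volume. It permutes the components of $M\setminus\mathrm{Fix}(g)$, so a lift of some $f^\nu$ preserves $X$. Take $\nu\ge1$ minimal. In each fiber of $X$, the $g$-orbit of an interior point accumulates on both endpoints. So again all points of a fiber of $X$ are equivalent.

### 5.2. Volume-preserving maps

We first construct an invariant center metric on $X$. For $p,q$ in one fiber of $X$, let
$$L_{pq}:(E_f^s\oplus E_f^u)(p)\to(E_f^s\oplus E_f^u)(q)$$
be the sum of the derivatives at $p$ of the two maps $\eta(v)p\mapsto\eta(v)q$, for $v\in E^s$ and $v\in E^u$. It is continuous in $(p,q)$, and
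$$L_{qz}L_{pq}=L_{pz},\qquad Df\circ L_{pq}=L_{fp,fq}\circ Df.$$

Choose a volume element on $E_f^s\oplus E_f^u$ at one point of a fiber, and transport it along the fiber by $L$. Dividing the volume of $M$ by it gives a length element on that fiber of $X$. Normalize the total length to be $1$. The result does not depend on the choices. So it is a continuous $f^\nu$-invariant metric on $E^c_f|X$, and Lemma 4 applies.

This metric is also $G$-invariant. Measured in it, the fiber derivative of $\eta(v)$ at $p$ equals that of $\eta(A^{\nu m}v)$ at $f^{\nu m}p$. The latter tends to $1$ as $A^{\nu m}v\to0$.

Next we show that the center foliation is $C^\infty$ in the interior of $X$. Inside a local center-stable leaf, project along center leaves onto one stable leaf. This projection is constant on center leaves. On stable leaves it is a uniformly $C^\infty$ local diffeomorphism, because points of a fiber are equivalent. By Journé's lemma it is a uniformly $C^\infty$ submersion.

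Its kernel $E_f^c$ is therefore uniformly $C^\infty$ along center-stable leaves. The same holds along center-unstable leaves. One more application of Journé's lemma shows that $E_f^c$ is $C^\infty$.

In case (a), the center foliation is thus a smooth circle fibration with global section $\mathbb T^n\times\{0\}$. The conditional probability measures of volume on its fibers are smooth and $f$-invariant. Rotation with respect to them is a smooth free circle action $\phi_s$ commuting with $f$. In the coordinates $(x,s)\mapsto\phi_s(x,0)$,
$$f(x,s)=(\bar f(x),\,s+\varphi(x)),$$
where $\bar f$ is Anosov. The rotations lie in $Z^c$ and are transitive on fibers. Since $Z^c$ acts freely, $Z^c=\mathbb T$. This is alternative 2.

In case (b), let $\tau$ be the distance from the lower boundary of $X$ in the invariant metric. It is invariant under $G$ and $f^\nu$. So its level sets are graphs invariant under both.

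Project along these graphs onto one fiber. This projection is constant on stable and unstable leaves. On fibers it is given by holonomies $\eta(v)\eta(w)$ with $v,w$ bounded. By Lemma 4 and two applications of Journé's lemma, it is a $C^\infty$ submersion in the interior of $X$.

The graphs and the fibers thus form two transverse smooth foliations of the interior, and each graph meets each fiber once. They identify the interior smoothly with $\Sigma\times(0,1)$, where $\Sigma$ is one graph. In these coordinates $f^\nu=(f^\nu|\Sigma)\times\mathrm{id}$, and $f^\nu|\Sigma$ is Anosov.

The group $\mathrm{Diff}_c^\infty((0,1))$ acts on the second factor and commutes with $f^\nu$. Transport this action by $f,\dots,f^{\nu-1}$ to the disjoint images of the region in $M$, and extend it by the identity. This embeds the group in $Z(f)$, so alternative 4 holds.

### 5.3. Accessible maps

For related results on $Z^c$ in this setting, see [DWX2, W]. If $f$ is accessible, then $\Lambda=\emptyset$ by Lemma 2. So $H$ is transitive on fibers and we are in case (a).

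The unique minimal set of $Z^c$ on a fiber is $H$-invariant, so it is the whole fiber. An element of $H$ that fixes a point fixes its dense $Z^c$-orbit, and hence its entire fiber.

By Lemma 3, $H$ acts on $\hat M_x$ as the full translation group in some $C^1$ coordinate. The deck transformation commutes with $H$, so it is one of these translations. Therefore $H$ acts on $M_x$ as the full rotation group of a unique invariant probability measure $m_x$, which has continuous positive density.

Since $G$ and $f$ normalize $H$, they preserve the family $(m_x)$. By $G$-invariance its density is continuous on $M$. By $f$-invariance, Lemma 4 applies.

Let $\phi_s$ be rotation by $s$ with respect to $(m_x)$. It commutes with $f$ and $G$. On $M_0$ it agrees with an element of $H$, so it is $C^\infty$ there. Conjugating by holonomies shows that it is uniformly $C^\infty$ along all fibers. Since $\phi_sp\approx p$, it is also uniformly $C^\infty$ along stable and unstable leaves.

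By Journé's lemma each $\phi_s$ is smooth. A continuous Lie group action by smooth maps is smooth [MZ, §5.2]. We conclude as in case (a) above that alternative 2 holds. This completes the proof of Theorem A. ∎

## 6. Finite regularity is sharp in Theorem B

Let $A\in\mathrm{SL}(3,\mathbb Z)$ be irreducible with positive real eigenvalues. Let $\Gamma\cong\mathbb Z^2$ be the group of matrices in its centralizer that have positive eigenvalues. Let $v_0$ be a common eigenvector, with $Bv_0=e^{\chi(B)}v_0$ for $B\in\Gamma$.

Let $h_s$ be the flow of a smooth vector field on $\mathbb T$ that equals $t\,\partial_t$ near $0$. Take an odd integer $N\ge3$, and a function $u$ on $\mathbb T$ that is smooth away from $0$ and equals $|t|^N$ near $0$. For $\zeta>0$, conjugate the action $B\times h_{\chi(B)/N}$ by the map $(x,t)\mapsto(x+\zeta u(t)v_0,\,t)$. The result is
$$\alpha(B)(x,t)=\Big(Bx+\zeta\big[u(h_{\chi(B)/N}t)-e^{\chi(B)}u(t)\big]v_0,\;\;h_{\chi(B)/N}t\Big).$$
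The bracket vanishes near $t=0$, so $\alpha$ is a $C^\infty$ higher rank action. Taking $N$ large and then $\zeta$ small makes $f=\alpha(A)$ arbitrarily $C^\infty$-close to $A\times\mathrm{id}$.

The curves $t\mapsto(x+\zeta u(t)v_0,\,t)$ have iterates of bounded length, so they are the center leaves. They are not $C^N$. A $C^N$ conjugacy from a product $A\times h$ would send vertical circles to $C^N$ circles whose iterates have bounded length. These would be center leaves, so no such conjugacy exists. Thus part 1 of Theorem B fails for $r=\infty$.
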